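\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\ii}{\sqrt{-1}}

\title[Projective normality of general abelian varieties]{Theta constants and projective normality of general abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle

\noindent {\bf Abstract.} {\it For all but finitely many polarization types, counted over all dimensions together, we decide whether the general polarized abelian variety $(A,L)$ of that type is projectively normal. In dimension $n$ the condition is that $h^0(A,L)\geq 2^{n+1}-1$ and that the type avoids two explicit families. In particular, the classification is complete in every sufficiently large dimension.}

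\section{Introduction and Statement of Results}

Let $(A,L)$ be a complex polarized abelian variety of dimension $n$ and type $d_1|d_2|\cdots|d_n$, so that $h^0(A,L)=d_1\cdots d_n$. It is {\it projectively normal} if all the maps
\[
\rho_r:\mathrm{Sym}^rH^0(A,L)\to H^0(A,L^{\otimes r}),\qquad r\geq1,
\]
are onto. Comparing dimensions for $r=2$ gives the necessary condition
\begin{equation}\label{nec}
d_1\cdots d_n\geq 2^{n+1}-1 .
\end{equation}
We ask for which types the general $(A,L)$ is projectively normal. Iyer \cite{Iy} showed that $h^0(A,L)>2^nn!$ suffices when $A$ is simple. Hwang and To obtained an exponential bound by means of the Buser--Sarnak invariant.

\begin{thm}[{\cite[Theorem 1.3]{HT}}]\label{HT}
A general $(A,L)$ of a given type is projectively normal if $h^0(A,L)\geq\frac{8^n}{2}\cdot\frac{n^n}{n!}$.
\end{thm}

Ito lowered the base of the exponential from $8e$ to $4$, and he settled the types $(1,\dots,1,d)$.

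\begin{thm}[\cite{It1,It3}]\label{Ito}
A general $(A,L)$ of a given type is projectively normal if $h^0(A,L)\geq2^{2n-1}$ and the type is not $(2,4,\dots,4)$. The same holds if the type is $(1,\dots,1,d)$ with $d\geq2^{n+1}-1$.
\end{thm}

Condition (\ref{nec}) is not sufficient in general, because of the following two families of types:
\begin{enumerate}
\item[(I)] some $d_i$ equals $2$, and either $d_n\leq4$ or $d_1\cdots d_n=2^{n+1}$;
\item[(II)] $d_1=1$, and the type is $(1,\dots,1,3,\dots,3)$ or $(1,\dots,1,3,\dots,3,6)$.
\end{enumerate}
Family (I) was found by Fuentes Garc\'{\i}a \cite{FG}, extending work of Rubei \cite{Ru}. He also conjectured that the type $(1,3,\dots,3,6)$ is never projectively normal. For the types in (II) with $d_n=3$, the failure follows from a bound of Alvarado and Pareschi \cite[Corollary E]{AP} together with \cite[Section 7]{It2}.

Our main result says that there is no other obstruction, except possibly for finitely many types.

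\begin{thm}\label{main}
{\rm(i)} No polarized abelian variety whose type belongs to {\rm(I)} or {\rm(II)} is projectively normal.

{\rm(ii)} There is an effectively computable finite set $\Sigma$ of types, independent of the dimension, with the following property. A general $n$-dimensional polarized abelian variety $(A,L)$ of a given type outside $\Sigma$ is projectively normal if and only if
\[
h^0(A,L)\geq2^{n+1}-1
\]
and the type belongs neither to {\rm(I)} nor to {\rm(II)}. Every type in $\Sigma$ has an odd entry greater than $1$.
\end{thm}

Thus, for all large $n$, the sufficient conditions of Theorems \ref{HT} and \ref{Ito} are replaced by a necessary and sufficient one that covers every type. We expect that $\Sigma$ can be taken empty, but we have not proved this, and the set given by our proof is very large. For $n=3,4$ the criterion agrees, for all types, with the computer calculations in \cite{FG}.

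The proof is organized as follows. Following \cite{Iy} and \cite{FG}, Section \ref{S2} reduces the problem to the rank of certain matrices of theta constants. In Section \ref{S3} we solve a discrete transport problem in order to find a minor with a Fourier coefficient in which no cancellation can occur. This succeeds as soon as $d_n$ exceeds an absolute constant (Proposition \ref{large}). The argument is similar in spirit to the tropical independence used for curves in \cite{JP}. In Section \ref{S4} we treat bounded $d_n$ by Hermite--Pad\'e interpolation, and reach the bound (\ref{nec}) up to an exponentially small relative error (Proposition \ref{bounded}). The starting point there, Lemma \ref{basic}(i) and (ii), is an analytic counterpart of the estimates along flags of abelian subvarieties in \cite{It1,It3}. In Section \ref{S5} the remaining error is removed by a theorem of Tijdeman on integers with small prime factors.

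\section{Matrices of theta constants}\label{S2}

In this section we describe $\rho_2$ by explicit matrices and derive the obstructions from them.

Let $D=(d_1,\dots,d_n)$ be a sequence of positive integers, also viewed as a diagonal matrix. We impose divisibility only when we call $D$ a type. Put $V(D)=\prod(d_i/2)$. For $\tau$ in the Siegel upper half space write $\tau[m]=m^T\tau m$. The functions
\[
\theta_a(z)=\sum_{p\in a+D\Z^n}e^{\pi\ii(\tau[p]+2p^Tz)},\qquad a\in\Z^n/D\Z^n,
\]
form a basis of sections of an ample line bundle $L_\tau$ on $\C^n/(\Z^n+\tau D\Z^n)$. Its type is given by the elementary divisors of $D$, and up to translation every polarized abelian variety of this type arises in this way (cf. \cite[Chapter 8]{BL}).

A {\it characteristic} is a choice of $c_i\in\{0,1\}$ and $\chi_i\in\{\pm1\}$ for each $i$ with $d_i$ even. Put $M_i=c_i+2\Z$ for such $i$, put $M_i=\Z$ if $d_i$ is odd, and let $M=\prod M_i$. The classes in $X=M/2\Z^n$ are called {\it rows} and those in $Y=M/D\Z^n$ {\it columns}. Note that $|Y|/|X|=V(D)$. For each even $d_i$ fix a function $M_i\to\{\pm1\}$ that is multiplied by $\chi_i$ under translation by $d_i$, and let $\chi:M\to\{\pm1\}$ be the product of these functions. Define the matrix $\Theta=\Theta(\tau)$ by
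\begin{equation}\label{Theta}
\Theta_{x,y}=\sum_{m\in x\cap y}\chi(m)e^{\pi\ii\,\tau[m]/2},\qquad x\in X,\ y\in Y.
\end{equation}

\begin{lemma}\label{red}
$L_\tau$ is projectively normal if and only if $\Theta(\tau)$ has rank $|X|$ for every characteristic.
\end{lemma}

\begin{proof}
By \cite[Proposition 2.1]{Iy}, projective normality is equivalent to the surjectivity of $\rho_2$. The functions $\vartheta_b=\sum_{p\in b+2D\Z^n}e^{\pi\ii(\tau[p]/2+2p^Tz)}$ form a basis of $H^0(L_\tau^{\otimes2})$, and multiplying series gives
\[
\theta_a\theta_{c-a}=\sum_{k\in\{0,1\}^n}\Big(\sum_{m\in 2a-c+Dk+2D\Z^n}e^{\pi\ii\,\tau[m]/2}\Big)\vartheta_{c+Dk}.
\]
So $\rho_2$ is onto if and only if, for each $c\in\Z^n$, the coefficient vectors obtained for $a\in\Z^n$ span $\C^{2^n}$. For odd $d_i$, the index $k_i$ records the parity of $m_i$. For even $d_i$ we take the Fourier transform in $k_i$, with dual variable $\chi_i$. Replacing $a_i$ by $a_i+d_i/2$ then multiplies each component by its $\chi_i$. Hence the span is the direct sum of its components for the various $(\chi_i)$, and each of these is the column space of a matrix (\ref{Theta}).
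\end{proof}

The sign $\chi(m)\chi(-m)$ depends only on the column $y$ of $m$. So the columns $y$ and $-y$ of $\Theta$ agree up to sign. If $y=-y$, the terms of $m$ and $-m$ either always add or always cancel. Define the {\it weight} $\omega(y)$ to be $1$ if $y\neq-y$, and $1+\chi(m)\chi(-m)\in\{0,2\}$ if $y=-y$. Then $\Theta$ can have rank $|X|$ only if
\begin{equation}\label{count}
\sum_{y\in Y}\omega(y)\geq2|X|.
\end{equation}

\begin{lemma}\label{num}
A type satisfies {\rm(\ref{count})} for every characteristic if and only if it satisfies {\rm(\ref{nec})} and does not belong to {\rm(I)}.
\end{lemma}

\begin{proof}
We have $\sum\omega(y)=|Y|+\prod t_i$, where $t_i=1$ for odd $d_i$. As the characteristic varies, $t_i$ takes the values $\pm1$ if $d_i\equiv2\pmod4$, and the values $0,2$ if $4|d_i$. Let $s_1$ and $s_2$ be the numbers of entries of these two kinds, and let $N=\prod d_i$. Then (\ref{count}) reads $N+2^{s_1+s_2}\prod t_i\geq2^{n+1}$.

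If $s_1=0$, this holds for all characteristics exactly when (\ref{nec}) does. If $s_1>0$, it holds for all characteristics exactly when $N\geq2^{n+1}+P$, where $P=2^{s_1+2s_2}$. As $P$ is a power of $2$ dividing $N$, this means $N>\max(2^{n+1},P)$. Finally, $N=P$ if and only if all $d_i$ divide $4$.
\end{proof}

\begin{proposition}\label{famII}
No polarized abelian variety whose type belongs to {\rm(II)} is projectively normal.
\end{proposition}

\begin{proof}
We may take $D$ with $d_1,\dots,d_{n-1}\in\{1,3\}$ and $d_n\in\{1,2\}$. If $d_n=1$, put $w(p)=p_n$. If $d_n=2$, let $\chi_4$ be the nontrivial Dirichlet character modulo $4$, choose the characteristic with $\chi(m)=\chi_4(m_n)$, and put $w(p)=\chi_4(p_n)$. Let $P$ consist of the $p\in\Z^n$ with $p_i\equiv0\pmod3$ if $d_i=3$ and $p_i\equiv1\pmod3$ otherwise. Put
\[
\gamma_x=\sum_{p\in P\cap x}w(p)e^{\pi\ii\,\tau[p]/6}.
\]
Since $P\cap(-P)=\emptyset$, the exponentials are distinct, and $\gamma_x\neq0$ for general $\tau$. For a column $y$ we have
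\begin{equation}\label{A2}
\sum_x\gamma_x\Theta_{x,y}=\sum_{(p,m)}w(p)\chi(m)e^{\pi\ii(\tau[p]+3\tau[m])/6},
\end{equation}
where $p\in P$, $m\equiv p\pmod 2$, and $m_i\equiv y_i\pmod3$ whenever $d_i=3$. The map
\[
(p,m)\mapsto\Big(\frac{-p-3m}2,\frac{p-m}2\Big)
\]
has order $3$ and preserves both the index set and the exponent.

We claim that $w(p)\chi(m)$ sums to zero over each orbit. This is clear if $d_n=1$. If $d_n=2$, the values of $(p_n,m_n)$ along an orbit are of the form $(2a,2b)$, $(-a-3b,a-b)$, $(-a+3b,-a-b)$. The corresponding values of $\chi_4(p_nm_n)$ are $0,0,0$ or $0,-1,1$. So (\ref{A2}) vanishes. The rows of $\Theta$ are therefore dependent for general $\tau$, hence for all $\tau$, and Lemma \ref{red} applies.
\end{proof}

\section{Rigid transport plans}\label{S3}

In this section we prove that (\ref{count}) is sufficient in the critical range when $D$ has a large entry (see Proposition \ref{large}). We fix $D$ and a characteristic. The order of the entries will be chosen later. All constants implied by $O(\cdot)$ are absolute.

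For $0\leq l\leq n$ let $M^l=M_1\times\dots\times M_l$, with rows and columns defined as before. The weight $\omega(y)$ of a column of $M^l$ is the mean weight of the columns of $M$ above it. It lies in $[0,2]$, and it equals $1$ unless $y=-y$. A {\it plan of length $l$} is a finitely supported even function $f:M^l\to\R_{\geq0}$ that gives mass $\omega(y)$ to each column $y$ and the same mass to all rows. We denote the mass of a row by $2\kappa$. Thus
\[
\kappa=\tfrac12\,\bar\omega\,V(d_1,\dots,d_l),
\]
where $\bar\omega$ is the mean of all weights. The elements of the support are called the {\it vectors of $f$}. We call $f$ {\it rigid} if no other plan has the same moment matrix $\sum f(m)mm^T$.

\begin{lemma}\label{rigid}
If {\rm(\ref{count})} holds and there is a rigid plan of length $n$, then $\Theta$ has rank $|X|$ for general $\tau$.
\end{lemma}

\begin{proof}
Let $\bar Y$ be the set of classes $\{y,-y\}$ of nonzero weight. Regard each $\{m,-m\}$ in such a class as an edge joining a row to an element of $\bar Y$. Give each edge half of its mass under the plan. The total is then $1$ at each element of $\bar Y$ and $\kappa\geq1$ at each row. By Hall's theorem, the edges of positive mass contain a matching that covers $X$.

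Consider the maximal minor of $\Theta$ on the columns used by this matching. It is a Fourier series with one term for each perfect matching $(\pm m_x)_{x\in X}$ onto these columns. The term is a nonzero multiple of $\exp(\frac12\pi\ii\sum\tau[m_x])$. If a second matching had the same matrix $\sum m_xm_x^T$ as ours, then moving a small mass from our edges to its edges would contradict rigidity. So the minor has a nonzero Fourier coefficient.
\end{proof}

We construct rigid plans one coordinate at a time, starting from the unique plan of length $0$. A plan $F$ of length $l+1$ {\it extends} $f$ if its push-forward to $M^l$ is $|M_{l+1}/d_{l+1}\Z|\cdot f$. Suppose that $f$ is rigid, and that we successively maximize or minimize over the extensions of $f$ several sums $\sum F\cdot Q$, with $Q$ a real quadratic form. If a single extension remains, it is rigid. Indeed, a plan with the same moments must extend $f$, and it gives the same values to all these sums.

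We will use that, on a finite set, any lexicographic order with respect to linear forms is induced by a single linear form.

Suppose first that $d_{l+1}=1$, and let $\lambda$ be a linear form that is injective on the vectors of $f$. Denote the new coordinate by $k$. Half of the mass must have $k$ odd, so minimizing $\sum Fk^2$ forces $|k|\leq1$. Maximizing $\sum F\lambda(m)k$ then leaves one extension. In each row, the half of the mass with the largest $|\lambda(m)|$ receives $k=\operatorname{sgn}\lambda(m)$, and the other half receives $k=0$. (For $m=0$ the two signs are used equally.) We call this {\it halving} with respect to $\lambda$.

Call a plan {\it one-signed} if, in each column $y\neq-y$, the first nonzero coordinates of its vectors all have the same sign.

\begin{lemma}\label{even}
If $d=d_{l+1}$ is even, every rigid one-signed plan of length $l$ has a rigid one-signed extension.
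\end{lemma}

\begin{proof}
The condition on rows is automatic, so we may work above each pair of columns $\pm y$ separately. Minimizing $\sum Fk^2$ forces $|k|\leq d/2$. Next maximize $\sum F\lambda(m)k$, where $\lambda$ induces the lexicographic order.

If $y\neq-y$, we may assume that $\lambda>0$ on the vectors in $y$. Then $k=-d/2$ is not used above $y$, and the unique optimum couples the distributions of $\lambda(m)$ and $k$ in increasing order. If $y=-y$, the unique even optimum has $\lambda(m)k\geq0$ and couples $|\lambda(m)|$ and $|k|$ in increasing order. In both cases the result is one-signed.
\end{proof}

The odd entries need more care. The coordinates $m_i$ with $d_i=1$ will be called {\it heights}, and we denote them in order by $\eta_1,\dots,\eta_t$. A {\it group} is the set of all vectors of $f$ with a given column and given heights. A {\it fork of index $i$} is the set of all vectors of $f$ with a given column and given $\eta_1,\dots,\eta_{i-1}$, provided that $\eta_i$ is not constant on it. We call $f$ {\it clean} if $t\geq1$ and the following hold.
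\begin{enumerate}
\item[(C1)] The heights of each vector of $f$ lie in $\{0,1\}^t\cup\{0,-1\}^t$, and $\eta_i$ takes only two values on each fork of index $i$.
\item[(C2)] Each group consists of one vector.
\end{enumerate}
A vector of $f$ is {\it ordinary} if it is the only one in its column $y$ and $y\neq-y$. It then has mass $1$. The other vectors are {\it special}.

Let $d=d_{l+1}=2h+1\geq3$ and $\zeta=\lfloor d/4\rfloor$. From now on we use $k=m_{l+1}-\zeta\eta_1$ as the new coordinate. Put $\varepsilon(k)=1$ if $k\equiv h+1\pmod2$, and $\varepsilon(k)=0$ otherwise. There are $d$-periodic functions $\phi$ and $\sigma$ on $\Z$ such that
\begin{align}
k^2-d\varepsilon(k)&\geq\phi(k),\quad\text{with equality iff }|k|\leq h+1,\label{phi}\\
k-d\varepsilon(k)&\leq\sigma(k)\ \text{ for }|k|\leq h+1,\quad\text{with equality iff }k\neq-h-1.\label{sigma}
\end{align}
Indeed, both left sides take equal values at $k=-h$ and $k=h+1$, and the other comparisons are immediate. Note that $\sigma(k)\equiv k\pmod d$.

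Given numbers $g(G,k)\geq0$, indexed by the groups $G$ and by $k\in\Z/d$, call an extension {\it regular} if
\begin{itemize}
\item it puts mass $g(G,k)$ on the residue $k$ above $G$, and
\item its vectors satisfy $|k|\leq h+1$ and $\eta_ik\neq-h-1$ for all $i$.
\end{itemize}
The {\it imbalance} of $G$ is $\iota(G)=\sum_{|k|\leq h}(1-2\varepsilon(k))g(G,k)$.

\begin{lemma}\label{reg}
Let $f$ satisfy {\rm(C1)}, with $t\geq1$. There are numbers $g(G,k)=g(-G,-k)\in[0,2]$, compatible with $f$ and with the weights of the new columns, such that the following hold.

{\rm(i)} If regular extensions exist, they are exactly the extensions left after minimizing $\sum Fk^2$ and then maximizing $\sum F\eta_1k,\dots,\sum F\eta_tk$.

{\rm(ii)} A regular extension has at most one fork of index $i$ above each fork of index $i$.

{\rm(iii)} The imbalance is $1$ for an ordinary vector. It is $O(d)$ for every group, and $O(1)$ if $t=1$.
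\end{lemma}

\begin{proof}
Above a row of $f$, exactly half of the mass has $\varepsilon(k)=1$, and each $|\eta_i|$ is constant. So, up to constants, (\ref{phi}) and (\ref{sigma}) bound the sums in (i) by
\begin{equation}\label{relax}
\sum g(G,k)\phi(k),\qquad\sum g(G,k)\,|\eta_i|\,\sigma(\eta_ik)\quad(1\leq i\leq t),
\end{equation}
where $g$ is induced by the extension. Equality holds throughout exactly under the stated conditions on $k$. We define $g$ by optimizing the sums (\ref{relax}) successively, subject only to the masses of the groups and the weights of the new columns. This is a separate problem for each column of $f$.

Suppose that $\eta_1$ takes two values $a,b$ on the column. The first two sums depend only on how each class $z=m_{l+1}\bmod d$ is shared between $a$ and $b$. In the second sum, the coefficients for $a$ and $b$ differ by an integer congruent to $(a-b)z+\text{const}$ modulo $d$. As $|a-b|\leq2$ and $d$ is odd, these differences are distinct. So the two sums order the classes strictly, the optimal sharing is unique, and at most one class is divided. The same argument then applies to each fork of index $2,\dots,t$ in turn. Hence $g$ is unique, and so even. This proves (i) and (ii).

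In (iii) only the case $t=1$, $d\geq8$ of a fork needs proof. Let $\|z\|$ be the distance to $d\Z$. Then $|\phi(z)-\|z\|^2|\leq d$. The function $\|z-a\zeta\|^2-\|z-b\zeta\|^2$ on $\R/d\Z$ is linear on each of two arcs, with slopes at least $d/4$ in absolute value. Also, all but at most one of the new columns above our column have weight $1$. So, apart from $O(1)$ residues, $g(G,\cdot)$ is the indicator function of an arc. Its alternating sum is $O(1)$.
\end{proof}

Order $M^l$ lexicographically by $(\sum\eta_i,m_1,\dots,m_l)$, and let $\lambda$ induce this {\it standard order} on the vectors in question. For a clean plan, let $E\geq1$ be an upper bound, in every row, for the sum of $1+|\iota|$ over the special vectors.

\begin{lemma}\label{one}
There is an absolute constant $C_1$ with the following property. Let $f$ be rigid and clean with $\kappa\geq C_1E$, and let the next entries of $D$ be $(d,1)$ with $d\geq3$ odd. Then $f$ extends over these entries to a rigid clean plan. Each fork has at most one fork of the same index above it, and each row meets $O(1)$ forks of the new index. The zero vector receives only values $|k|\leq h$ at an odd entry $d\geq3$, and only the height $0$.
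\end{lemma}

\begin{proof}
Fix a row of $f$. Above it, a regular extension is determined by the numbers $b(m)=F(m,h+1)\in[0,g(m,h+1)]$, because $F(m,-h-1)=b(-m)$. If the heights in the row are nonzero, we must have $b(m)=0$ for $m<0$. The two new rows have equal mass if and only if
\begin{equation}\label{bal}
4\sum b(m)=\sum\iota(m).
\end{equation}
Thus $\sum b(m)=\kappa/2+O(E)$, while the positive vectors allow a total of $\kappa+O(E)$. So regular extensions exist. Among them we maximize
\[
\sum F\lambda(m)k=2d\sum\lambda(m)b(m)+\text{const}.
\]
The unique optimum fills the $b(m)$ from the largest $m$ downwards. It stops at a positive vector $m^*$, which we call the {\it pivot}. In particular $b(0)=0$. This extension is rigid. Up to sign, its only possible group with more than one element above our row is $\{(m^*,h+1),(m^*,-h)\}$.

Now halve with respect to the lexicographic order on $(\sum\eta_i,k,m_1,\dots,m_l)$. In each row the largest vectors, of total mass $d\kappa/4$, receive the new height $1$, and their negatives receive $-1$. We claim that each vector in the above pair receives a single height, and that the two heights differ.

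The positive vectors with $k=h+1$ have mass $\kappa/2+O(E)$ and are the largest in their row. So $(m^*,h+1)$ receives $1$. If the old heights are nonzero, the positive vectors with $k=-h$ have mass $\kappa/2+O(E)$ and are the smallest positive ones in their row. So $(m^*,-h)$ receives $0$. If the old heights are zero, the vectors with $k=h$ have mass $3\kappa/2+O(E)$ and are the largest in their row, and $(-m^*,h)$ is the smallest of them. Since $|3/2-d/4|\geq1/4$, the vector $(m^*,-h)$ receives a single height, which is $0$ or $-1$. This proves the claim.

The halving divides at most one pair of opposite vectors in each row, and it gives height $0$ to the zero vector. A nonzero new height has the sign of the old heights, if these are not all zero. The assertions follow from this, the claim and Lemma \ref{reg}(ii).
\end{proof}

Lemma \ref{one} multiplies $\kappa$ by $d/4$, which is less than $1$ for $d=3$. We therefore treat the entries $3$ in pairs.

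\begin{lemma}\label{two}
After enlarging $C_1$, Lemma \ref{one} also holds when the next entries are $(3,3,1)$.
\end{lemma}

\begin{proof}
Fix a row of $f$. The {\it position} of a positive vector is the mass of the smaller positive vectors in the row, divided by $\kappa$. Vectors above it inherit its position. All positions below are given up to $O(E/\kappa)$.

Extend over the first $3$ as in Lemma \ref{one}. The pivot $m^*$ has position $1/2$. Let $R^+$ and $R^-$ be the new rows with $\varepsilon=1$ and $\varepsilon=0$. As a function of position, $R^+$ has density $1$ before the pivot and $2$ after it, and $R^-$ has density $2$ before and $1$ after. Their medians are $5/8$ and $3/8$. Each has $O(E)$ special vectors. Up to sign, the only possible group with two elements consists of $m^+=(m^*,2)\in R^+$ and $m^-=(m^*,-1)\in R^-$.

Apply Lemma \ref{reg} to the second $3$, and again maximize $\sum F\lambda(m)k$ for the standard order. We must now also choose how $m^+$ and $m^-$ share the masses $g(\{m^+,m^-\},k)$. For any such choice, (\ref{bal}) can be solved as before, with a unique optimum whose pivots $p^\pm\in R^\pm$ have positions $5/8$ and $3/8$. Hence $m^+$ uses only $k\in\{-1,0,1\}$, and $m^-$ uses only $k\in\{0,1,2\}$.

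Move a small mass of $m^+$ from the residue $0$ to $-1$, or from $-1$ to $1$. Make the opposite move for $m^-$, and restore (\ref{bal}) at the pivots. The sum changes by a positive multiple of
\[
3\lambda(p^+)-\lambda(m^+)-2\lambda(m^-),\quad\text{respectively}\quad 2\lambda(m^+)+\lambda(m^-)-3\lambda(p^-).
\]
Both numbers are positive, and a move from $0$ to $1$ gives their sum. So $m^+$ must take as much as possible of the residue $1$, and then as much as possible of $-1$. The optimum is unique, and the extension is rigid.

Finally halve with respect to the standard order. The densities of the four rows $R^{\pm\pm}$ are obtained by applying the rule above once more, at $5/8$ and at $3/8$. For example, on the intervals cut out by $1/2$ and $5/8$, the row $R^{++}$ has densities $1,2,4$ and the row $R^{+-}$ has densities $2,4,2$. The medians of $R^{--},R^{-+},R^{+-},R^{++}$ are
\[
9/32,\qquad15/32,\qquad17/32,\qquad23/32.
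\]
Every group has at most two elements. Up to sign there are at most five groups with two:
\begin{itemize}
\item one at position $12/32$, joining $R^{--}$ to $R^{-+}$;
\item up to three at position $16/32$, each joining a row $R^{-\pm}$ to a row $R^{+\pm}$;
\item one at position $20/32$, joining $R^{+-}$ to $R^{++}$.
\end{itemize}
Each lies strictly between the medians of its two rows. So its vectors receive the single heights $0$ and $1$, and we conclude as in Lemma \ref{one}.
\end{proof}

We can now prove the main result of this section.

\begin{proposition}\label{large}
There is an absolute constant $C_0$ with the following property. Let $D$ be a type, with a characteristic satisfying {\rm(\ref{count})}. Assume that either

{\rm(a)} $D$ has no odd entry greater than $1$, or

{\rm(b)} the largest entry $N$ of $D$ is at least $C_0$, and $V(D)\leq4$.

\noindent Then $\Theta$ has rank $|X|$ for general $\tau$.
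\end{proposition}

\begin{proof}
By Lemma \ref{rigid} it suffices to construct a rigid plan of length $n$. In case (a), apply Lemma \ref{even} to the even entries and then halve once for each entry $1$.

In case (b), begin with the entries $(N,1)$. Continue with the other odd entries greater than $1$ in decreasing order, arranged in blocks $(d,1)$ with $d\geq5$, blocks $(3,3,1)$, and at most one final block $(3,1)$. Then take the other even entries, and last the remaining entries $1$. Every block except $(3,1)$ has $V\geq9/8$. So there are enough entries $1$ for this arrangement, since otherwise $V(D)\geq3N/16>4$.

For the first entry, minimize $\sum Fm_1^2$. This leaves a single plan, supported in $|m_1|\leq(N+1)/2$. For even $N$ this is clear. For $N=2h+1$ it follows from (\ref{phi}) and (\ref{bal}), which give $4F(h+1)=1\pm(\omega(0)-1)\in[0,2]$. A column containing two vectors contains one near each end of the interval. Halving with respect to $m_1$ gives these the heights $1$ and $-1$. We obtain a rigid clean plan with $O(1)$ forks. Since $\bar\omega\geq1/2$, it has $\kappa\geq N/16$.

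We now apply Lemmas \ref{one} and \ref{two} to the blocks in turn. Before the $t$-th block there are $t$ heights, and each row meets $O(t)$ forks. At most two columns satisfy $y=-y$. By (C1) and (C2), a row and a column have at most two vectors of the plan in common. So each row has $O(t)$ special vectors. For $t=1$, Lemma \ref{reg}(iii) gives $E=O(1)$. For $t\geq2$, let $d'$ be the first entry of the first block. Then
\[
E=O(td'),\qquad\kappa\geq\frac N{16}\cdot\frac{d'}4\cdot\Big(\frac98\Big)^{t-2}.
\]
Hence $\kappa\geq C_1E$ at every stage, provided that $C_0$ is large enough.

If even entries remain, then $N$ is even, and we claim that the plan reached so far is one-signed. Let $y\neq-y$ be a column. If $y_1\neq0,N/2$, all its vectors have the same nonzero $m_1$. If $y_1=0$, they all lie above a single vector $(0,\dots,0,k)$ with $k\neq0$, by the last assertion of Lemmas \ref{one} and \ref{two}. If $y_1=N/2$, they satisfy $\eta_1=\operatorname{sgn}m_1$, so a column containing both signs is a fork of index $1$. There is at most one such fork with $y_1=N/2$, and by evenness it has $y=-y$. This proves the claim. We finish as in case (a).
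\end{proof}

\section{Interpolation by exponential sums}\label{S4}

In this section we treat types with bounded entries (see Proposition \ref{bounded}). Every sequence carries an arbitrary characteristic, and all estimates are independent of it.

Let $B=\{m\in M:|m_i|\leq(d_i+1)/2\text{ for all }i\}$. Given $K\geq1$, a complex quadratic form $Q$ and complex linear forms $u,v$, let $W_K(D)$ be spanned by the following $\C^X$-valued functions of a variable $t$:
\begin{equation}\label{W}
\Big(\sum_{m\in B\cap x\cap y}\chi(m)e^{Q(m)}(t+u(m))^je^{v(m)t}\Big)_{x\in X},\qquad y\in Y,\ 0\leq j<K.
\end{equation}
Let $\nu_K(D)$ be the largest $r$ such that $W_K(D)\to(\C[t]/t^r)^X$ is onto for some, and hence for general, $(Q,u,v)$. By semicontinuity, such surjectivity may be checked on limits of linear combinations of the generators, after rescaling $t$ and the rows.

By divided differences, surjectivity modulo $t^r$ implies surjectivity modulo $\prod_{j=1}^r(t-t_j)$ for all sufficiently small $t_j$. We will say that jets of total order $r$ can be prescribed at points near $0$.

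\begin{lemma}\label{ones}
Let $D$ consist of $c$ entries $1$ followed by a sequence $D^+$. If $\nu_1(D^+)\geq2^{c+1}-1$, then the matrix $\Theta$ of $D$ has rank $|X|$ for general $\tau$.
\end{lemma}

\begin{proof}
Put $\frac12\pi\ii\,\tau[m]=Q(m)-\Lambda|m|^2$ and let $\Lambda\to\infty$. Inequality (\ref{phi}) also holds for $d=1$. So, after rescaling rows and columns, $\Theta$ tends to the matrix with entries $\sum_{m\in B\cap x\cap y}\chi(m)e^{Q(m)}$.

Write $m=(\eta,m^+)$, and take $Q=Q^+(m^+)+\epsilon\,v(m^+)\sum_{i=1}^c2^{i-1}\eta_i$ with $Q^+,v$ general and $\epsilon\neq0$ small. The column space of the limit then consists of the tuples
\[
\Big(\sum_{\pm}w\big(\epsilon\textstyle\sum_{i\in S}\pm2^{i-1}\big)\Big)_{S\subset\{1,\dots,c\}},\qquad w\in W_1(D^+).
\]
The values $w(j\epsilon)$ with $|j|<2^c$ can be prescribed. The largest points occurring in the $2^c$ sums are distinct, so the sums can be prescribed as well.
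\end{proof}

Let $J$ be a finite set of {\it nodes} and $U$ a finite-dimensional vector space. Let $W$ be a finite-dimensional space of tuples $(w_e)_{e\in J}$ of entire $U$-valued functions. We say that $W$ {\it interpolates} $(r_e)$ if it maps onto $\bigoplus_eU\otimes\C[t]/t^{r_e}$. Suppose we are given a map $e\mapsto x(e)$ to another finite set, and numbers $\lambda_e$ that are distinct on each fiber. {\it Merging} the nodes gives the space
\[
W^\Lambda=\Big\{\Big(\sum_{x(e)=x}\exp(\Lambda\lambda_et)\,w_e(t)\Big)_x\ :\ w\in W\Big\}.
\]

\begin{lemma}\label{sep}
Let $r_e\geq0$ and $\psi_x$ be integers, and call $\ell_e=r_e-\psi_{x(e)}$ the level of $e$. Suppose that, for each integer $c$, the elements of $W$ that vanish at all nodes of level $<c$ interpolate $(r_e)_{\ell_e\geq c}$. Then $W^\Lambda$ interpolates $(\sum_{x(e)=x}r_e)_x$ for all large $\Lambda$.
\end{lemma}

\begin{proof}
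Fix $e$, $j<r_e$ and $\xi\in U$. Choose $w\in W$ vanishing at the nodes of level $<\ell_e$, with $w_e=t^j\xi+O(t^{r_e})$ and $w_{e'}=O(t^{r_{e'}})$ for $e'\neq e$. In its image in $W^\Lambda$, replace $t$ by $t/\Lambda$, multiply each row $x$ by $\Lambda^{\psi_x}$, and multiply the whole element by $\Lambda^{j-\psi_{x(e)}}$. The error term from any node $e'$ is $O(\Lambda^{j-\psi_{x(e)}-\ell_{e'}})$. It tends to $0$, since $j-\psi_{x(e)}<\ell_e\leq\ell_{e'}$. So the limit is $t^j\exp(\lambda_et)\xi$ in the row $x(e)$. For fixed $x$, the functions $t^j\exp(\lambda_et)$ form a basis of solutions of a linear differential equation of order $\sum r_e$ with constant coefficients. Hence their jets of that order are independent.
\end{proof}

\begin{lemma}\label{basic}
{\rm(i)} If $1\leq K'\leq\nu_K(D')$, then $\nu_K(D',D'')\geq\nu_{K'}(D'')$.

{\rm(ii)} For $d\geq3$ we have $\nu_K(d)\geq dK/2-1$. If all entries of $D$ are at least $3$, then $\nu_K(D)\geq(K-2)V(D)$.

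{\rm(iii)} If $D$ consists of $s$ even entries, then $\nu_1(D)\geq V(D)-2^s$.
\end{lemma}

\begin{proof}
(i) Write $m=(m',m'')$, $u=u'+u''$, $v=v'+v''$, and take $Q=Q'(m')+Q''(m'')+v'(m')u''(m'')$. The generators are those of $W_{K}(D'')$ with $(t+u''(m''))^j$ replaced by $w(t+u''(m''))$, where $w\in W_K(D')$. Replacing $(u',v')$ by $(u'/\epsilon,\epsilon v')$ replaces $w(s)$ by $w(\epsilon s)$. As $\epsilon\to0$, we obtain as limits all $s^j\xi$ with $j<K'$ and $\xi\in\C^{X'}$.

(ii) Take the elements of $B$ as nodes, with $\lambda_m=m$ and $u\neq0$. By Hermite interpolation, the polynomials belonging to one column interpolate any orders of sum at most $K$ at its one or two nodes. Put $r_m=K$ if $m$ is alone in its column.

If $d$ is even, give the order $\lfloor K/2\rfloor$ to the nodes $\pm d/2$, when they occur. If $d=2h+1$, let $r$ be an integer nearest to $K/4$. Give the order $r$ to $\pm(h+1)$ and the order $K-r$ to $\pm h$, and let $\psi$ equal $r$ and $K-r$ on their respective rows. In both cases the nodes of any one column have the same level, so Lemma \ref{sep} applies. The total is at least $dK/2-1$ in the even case. In the odd case the totals are $hK+2r$ and $(h+1)K-2r$, and these are also at least $dK/2-1$.

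Thus $\nu_K(d)-2\geq\frac d2(K-2)$, and the second assertion follows from (i) by induction.

(iii) Let $Q=\Lambda Q_0$, where $Q_0$ is real and takes equal values on $B$ only at opposite vectors. As $\Lambda\to\infty$, each column $y\neq-y$ yields a single exponential $e^{v(m)t}$. There are at least $V(D)-2^s$ such columns.
\end{proof}

By (ii), the relative loss in $\nu_K$ is small when $K$ is large, whereas we need the case $K=1$. We will show that a suitable block of odd entries doubles $K$ on a fixed fraction of the columns, at almost no cost on the others. This requires a more flexible form of Lemma \ref{sep}.

Consider a bipartite graph between a finite set $Y$ and the nodes. For each $y\in Y$ let $W_y$ be a space of tuples that vanish at the nodes not adjacent to $y$. A {\it flow} is a nonnegative function $f$ on the edges, and $f(y)$, $f(e)$ denote its sums at the vertices. We say that $(W_y)$ has {\it capacities} $(N_y)$ and {\it defect} $\beta\in\Z_{\geq0}$ if the following holds. For each $Y'\subset Y$ and each flow on the edges at $Y'$ with $f(y)\leq N_y$, the space $\sum_{y\in Y'}W_y$ interpolates all $(r_e)$ with $r_e\leq\max(f(e)-\beta,0)$.

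\begin{lemma}\label{merge}
In this situation, for large $\Lambda$, the family $(W_y^\Lambda)$ has capacities $(N_y)$ and defect $|J|(\beta+2)$ with respect to the merged graph.
\end{lemma}

\begin{proof}
Fix $Y'$ and a flow on the merged graph. Among the flows $f$ on the original edges at $Y'$ with the same sum at each $y$ and over each $x$, minimize $\frac12\sum f(e)^2$. There are Lagrange multipliers $\psi_x,\varphi_y$ such that $f(e)\geq\psi_{x(e)}+\varphi_y$ for each of these edges $(y,e)$, with equality if the edge carries flow. Put
\[
\psi'_x=\lfloor\psi_x\rfloor-\beta,\qquad r_e=\max\big(\psi'_{x(e)}+\lfloor f(e)-\psi_{x(e)}\rfloor,\,0\big).
\]
Then $f(e)-\beta-2\leq r_e\leq\max(f(e)-\beta,0)$. The level $r_e-\psi'_{x(e)}$ is at least $\lfloor f(e)-\psi_{x(e)}\rfloor$, with equality if $r_e>0$.

Let $c$ be an integer. The $y\in Y'$ with $\varphi_y\geq c$ are adjacent only to nodes of level $\geq c$, and they supply all the flow into each such node with $r_e>0$. So Lemma \ref{sep} applies. Only finitely many interpolation statements have to be verified, so one bound on $\Lambda$ serves for all of them.
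\end{proof}

\begin{lemma}\label{block}
Let $d\geq3$ be odd. For a suitable $l$, the box $B$ of the sequence $D'=(d,\dots,d)$ of length $l$ has a subset $T=-T$ with the following properties.

{\rm(a)} There are a real quadratic form $Q_0$ and functions $\psi,\varphi$ such that $Q_0(m)+\psi(x)+\varphi(y)\leq0$ for $m\in B\cap x\cap y$, with equality exactly on $T$.

{\rm(b)} Some positive function $f_0$ on $T$ has sum $1$ on each column and sum $(d/2)^l$ on each row.

{\rm(c)} Some $m^*\neq0$ is the only element of $T$ in its column, and $\pm m^*$ are the only elements of $T$ in its row that are proportional to $m^*$.
\end{lemma}

\begin{proof}
Write $d=2h+1$. Nonnegative functions on $B$ with the sums in (b) exist. For $l=1$, give mass $1/4$ to $\pm(h+1)$, mass $3/4$ to $\pm h$ and mass $1$ to the other points; in general take products. Given $Q_0$, maximize $\sum fQ_0$ over all such functions, and let $T$ be the union of the supports of the maximizers. Then $T=-T$ and (b) holds. Property (a) is strict complementarity in linear programming \cite{GT}. It remains to choose $Q_0$ so that (c) holds.

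If $d\geq7$, take $l=2$, $Q_0=0$ and $m^*=(1,h-1)$. Then $3m^*\notin B$, and (c) follows.

If $d=5$, take $l=2$, $Q_0=m_1m_2$ and $m^*=(1,-1)$. We must show that $(3,-3)\notin T$. Otherwise, comparison with $(-2,-3)$ and $(3,2)$ shows that the value of $\psi$ on the row of $m^*$ exceeds its values on the two rows of mixed parity by at least $15$. Then the twelve vectors $(\pm1,\pm1)$, $(\pm3,\pm1)$, $(\pm1,\pm3)$ are the only elements of $T$ in their columns. This is impossible, since their row has mass $25/4$.

If $d=3$, take $l=3j$ with $j$ large, and $Q_0=(\sum m_i)^2$. After averaging over permutations, $\psi$ depends only on the number $a$ of odd coordinates. Let $Z\subset\{0,\dots,l\}$ be the set where $\psi(a)-3a^2$ is maximal. Consider a column with $p$ coordinates $\equiv1$ and $q$ coordinates $\equiv-1\pmod3$. If a vector in it has $p'$ coordinates $-2$ and $q'$ coordinates $2$, then $a=p+q-p'-q'$ and
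\[
Q_0(m)+3a^2=4(p^2+pq+q^2)-12\big(p'(p-p')+q'(q-q')+p'q'\big).
\]
The last term vanishes exactly for $(p',q')=(0,0),(p,0),(0,q)$, where $a=p+q,q,p$. So, if one of $p,q,p+q$ lies in $Z$, the elements of $T$ in this column are those of the three vectors that have $a\in Z$.

It follows that $Z\neq\{0\}$, since otherwise the $2^l$ columns with $q=0$ would give all their mass to one row. Next, there are $27^{j+o(j)}$ columns with $(p,q)=(j,j+1)$, while the rows with $a\in\{j,j+1,2j+1\}$ have total mass only $(729/32)^{j+o(j)}$. Hence $j,j+1\notin Z$.

We claim that, for some $p,q\geq1$ with $p+q\leq l$, exactly one term of the triple $(p,q,p+q)$ lies in $Z$. If not, the triple $(1,j,j+1)$ gives $1\notin Z$, and the triples $(1,a,a+1)$ then give $Z=\{0\}$. This proves the claim. Such a column contains a single element $m^*$ of $T$. It has a coordinate $\pm1$ and $3m^*\notin B$, so (c) holds.
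\end{proof}

\begin{lemma}\label{gain}
Let $D'$ be as in Lemma \ref{block}. There are $\delta\in(0,1]$ and $\beta$, depending only on $d$, such that for all $D''$ and $K$
\[
\nu_K(D',D'')\geq V(D')N+2^{-l}\Delta-\beta
\]
whenever the real numbers $N,\Delta$ satisfy $N\leq\nu_K(D'')$, $2N+\Delta\leq\nu_{2K}(D'')$ and $0\leq\Delta\leq\delta N$.
\end{lemma}

\begin{proof}
Add a large multiple of $Q_0(m')$ to $Q$ and pass to the limit. By (a), we may then restrict the sums (\ref{W}) to $m'\in T$. Let $U=\C^{X''}$. Choose a linear form $v_0$ that vanishes at no integral vectors except those proportional to $m^*$.

First consider the columns of $D'$ other than those of $\pm m^*$, and regard the elements $m'$ of $T$ in them as separate nodes. Take $Q=Q''(m'')+u'(m')v''(m'')$ and $v'=0$. The space attached to a column consists of the tuples $(w(t+u'(m')))_{m'}$ with $w\in W_K(D'')$. If $u'$ is small and injective on $T$, this family has capacities $\nu_K(D'')$ and defect $0$. Now let $v'$ be a large multiple of a form injective on $T$, and merge the nodes that have the same row and the same value of $v_0$. By Lemma \ref{merge}, the merged family has the same capacities, with a defect depending only on $d$. This remains true for general $(Q,u,v)$.

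Next unite the two columns of $\pm m^*$ into one, attached to a single node. Take $Q=Q''(m'')+v'(m')u''(m'')$, $u'=0$ and $v'(m^*)=\epsilon$. With $s=t+u''(m'')$, the generators are those of $W_K(D'')$ with $s^j$ replaced by $s^je^{\pm\epsilon s}$. As $\epsilon\to0$, we obtain all $s^j$ with $j<2K$. So this column has capacity $\nu_{2K}(D'')$ for general $(Q,u,v)$.

By (c), $v_0$ takes distinct values on all the nodes in a row of $D'$, including the last node. Replace $v'$ by $v'+\Lambda v_0$ and apply Lemma \ref{merge} again. We get a family whose nodes are the rows of $D'$, with the above capacities and a defect depending only on $d$.

It remains to find a flow. The graph that $T$ defines between rows and columns is connected. Indeed, by (b), a component with $r$ rows has $r(d/2)^l$ columns, which forces $r=2^l$. So some real function $f_1$ on $T$ has sum $1$ on the column of $m^*$, sum $0$ on the other columns, and sum $2^{-l}$ on each row. If $\delta$ is small, $Nf_0+\Delta f_1$ is nonnegative. It respects the capacities and has sum $V(D')N+2^{-l}\Delta$ on each row.
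\end{proof}

We come to the main result of this section.

\begin{proposition}\label{bounded}
For every $C$ there are $\epsilon>0$ and $n_0$ with the following property. Let $D$ be a type of length $n\geq n_0$ with $d_n\leq C$, which has an odd entry greater than $1$ and does not belong to {\rm(II)}. If
\[
d_1\cdots d_n\geq2^{n+1}(1+e^{-\epsilon n}),
\]
then $\Theta$ has rank $|X|$ for every characteristic and general $\tau$.
\end{proposition}

\begin{proof}
Let $c$ be the number of entries $1$, and let $D^+$ consist of the other entries. By divisibility these are all at least $3$, and the even ones are at least $6$. If $c=0$, Lemma \ref{basic} gives $\nu_1(D^+)\geq1$, and Lemma \ref{ones} applies. So let $c\geq1$. We will show that
\begin{equation}\label{goal}
\nu_1(D^+)\geq(1-e^{-2\epsilon n})V(D^+)
\end{equation}
for some $\epsilon=\epsilon(C)>0$ and all large $n$. Since $V(D^+)\geq2^{c+1}(1+e^{-\epsilon n})$, Lemma \ref{ones} then finishes the proof.

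The sequence $D^+$ has at least $n/\log_2C$ entries. Let $s$ of them be even. Apply Lemma \ref{basic}(iii) to these, and then (i) and (ii). This gives $\nu_1(D^+)\geq(1-3(2/3)^s)V(D^+)$, which proves (\ref{goal}) if at least half of the entries are even.

Otherwise some odd $d\geq3$ occurs at least $n/(2C\log_2C)$ times. Let $D'$ be its block from Lemma \ref{block}. For a sequence $D_0$, let $D_i$ consist of $i$ copies of $D'$ followed by $D_0$. Up to order, we can write $D^+=D_I$, where $D_0$ contains the two largest entries, and both $I$ and the length of $D_0$ are at least $c'n$ with $c'=c'(C)>0$.

As $D$ does not belong to (II), either $d_n\geq7$, or $(d_{n-1},d_n)$ is $(5,5)$ or $(6,6)$. Lemma \ref{basic} gives
\[
\nu_1(d_n)\geq\lceil d_n/2\rceil-1,\qquad\nu_1(5,5)\geq4,\qquad\nu_1(6,6)\geq5.
\]
In each case $\nu_1-2\geq V/4$ for the entry or pair in question. Hence $\nu_2(D_0)\geq\nu_1(D_0)\geq V(D_0)/4$. Put
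\[
R_i(k)=\frac{\nu_{2^k}(D_i)}{2^kV(D_i)},\qquad\theta=\frac{15}{16}.
\]
Using Lemma \ref{basic}(ii) for $k\geq2$, we get $R_0(k)\geq1-\theta^{k+1}$ for all $k\geq0$.

Suppose that $1/32\leq\alpha\leq\alpha'\leq1$, with $R_i(k)\geq\alpha$ and $R_i(k+1)\geq\alpha'$. Apply Lemma \ref{gain} with $N=\alpha2^kV(D_i)$ and $\Delta=\frac\delta{32}(\alpha'-\alpha)2^kV(D_i)$. With $\gamma=\delta d^{-l}/32$, it yields
\[
R_{i+1}(k)\geq\alpha+\gamma(\alpha'-\alpha)-\beta/V(D_0).
\]
Since $V(D_0)\geq(3/2)^{c'n}$, we have $n\beta/V(D_0)\leq1/32$ for large $n$. Induction on $i\leq I$ now gives
\[
R_i(k)\geq1-\theta^{k+1}\Big(1-\frac\gamma{16}\Big)^i-\frac{i\beta}{V(D_0)}.
\]
The case $i=I$, $k=0$ implies (\ref{goal}).
\end{proof}

\section{Projective normality}\label{S5}

In this section we deduce Theorem \ref{main}. We need the following consequence of Baker's theory of linear forms in logarithms.

\begin{thm}[Tijdeman \cite{Ti}]\label{Tij}
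Let $C\geq3$, and let $N_1<N_2<\cdots$ be the positive integers whose prime factors are all at most $C$. There is an effectively computable $b=b(C)$ such that $N_{i+1}-N_i>N_i/(\log N_i)^b$ whenever $N_i\geq3$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
Part (i) follows from Lemmas \ref{red} and \ref{num} and Proposition \ref{famII}. Together with (\ref{nec}), it gives the necessity in (ii) for every type.

Conversely, let $D$ be a type that satisfies (\ref{nec}) and belongs to neither family. By Lemma \ref{num}, every characteristic satisfies (\ref{count}). There are finitely many characteristics, and projective normality is an open condition on the irreducible moduli space. By Lemma \ref{red}, it therefore suffices to show that each $\Theta$ has rank $|X|$ for general $\tau$.

If $D$ has no odd entry greater than $1$, this is Proposition \ref{large}(a). Assume from now on that $D$ has such an entry. Define $c$ and $D^+$ as in the proof of Proposition \ref{bounded}, and let $C_0\geq12$ be as in Proposition \ref{large}.

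Suppose that $d_n\geq C_0$. If $V(D)\leq4$, Proposition \ref{large}(b) applies. If $V(D)>4$, then Lemma \ref{basic}, applied with $d_n$ as the first entry, gives
\[
\nu_1(D^+)\geq(1-6/d_n)V(D^+)\geq2^{c-1}V(D)>2^{c+1},
\]
and Lemma \ref{ones} applies.

Suppose that $d_n<C_0$. The integers $N=d_1\cdots d_n$ and $2^{n+1}$ are distinct, and their prime factors are at most $C_0$. By Theorem \ref{Tij}, $|N-2^{n+1}|\geq2^{n+1}n^{-b'}$ for large $n$, with $b'$ an absolute constant. In view of (\ref{nec}), it follows that
\[
N\geq2^{n+1}(1+n^{-b'})\geq2^{n+1}(1+e^{-\epsilon n})
\]
for large $n$. So there is an absolute constant $n_1$ such that Proposition \ref{bounded} applies whenever $n\geq n_1$.

We may thus take for $\Sigma$ the finite set of types with $n<n_1$ and $d_n<C_0$ that have an odd entry greater than $1$. All constants in the proof are effectively computable.
\end{proof}

\end{document}
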